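# A quantitative central limit theorem for the free energy of all mixed $p$-spin models with external field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Dey and Panchenko proved a central limit theorem for the free energy of mixed even $p$-spin models with external field. They asked whether it extends to odd interactions and whether a rate of convergence can be obtained. We answer both questions. For every mixture, the total variation distance to the Gaussian law is $O(N^{-1/4}\log N)$. The bound is uniform down to zero temperature, so it covers the ground-state energy. We also prove a local limit theorem that extends to the whole moderate deviation range.

## 1. Introduction

Let $\xi(x)=\sum_{p\ge1}b_p^2x^p$, where $b_p\ge0$ and $\sum_p2^pb_p^2<\infty$. Put $\xi_0(x)=\xi(x)-b_1^2x$. We assume $\xi_0\not\equiv0$, since otherwise the spins do not interact. For $\sigma\in\{-1,1\}^N$ let
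$$H_N(\sigma)=Y(\sigma)+\sum_{i\le N}h_i\sigma_i,\qquad h_i=h+b_1g_i .$$
Here $Y$ is a centered Gaussian process with covariance $N\xi_0(\sigma\cdot\sigma'/N)$, and the $g_i$ are i.i.d. standard Gaussians independent of $Y$. Define
$$f_{N,\beta}=\frac1\beta\log\sum_\sigma e^{\beta H_N(\sigma)}\quad(1\le\beta<\infty),\qquad f_{N,\infty}=\max_\sigma H_N(\sigma).$$
The case $\beta=1$ is the model of [CDP]. It already covers every positive temperature, because $\xi$ and $h$ are arbitrary. Throughout we assume that the external field is present:
$$h^2+b_1^2>0 .$$

### Previous results

Guerra and Toninelli [GT] proved Gaussian fluctuations for the Sherrington–Kirkpatrick (SK) model with a field at high temperature. Chen, Dey and Panchenko [CDP] proved $\operatorname{Var}f_{N,1}\asymp N$ for all mixtures. They also proved a central limit theorem in total variation, without a rate, when $b_p=0$ for all odd $p\ge3$. Chen, Handschy and Lerman [CHL] proved the analogous theorem for the ground state of even models.

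Both all-temperature and ground-state proofs use disorder chaos for even mixtures. To my knowledge they remain the best results on the limit law at low temperature with a field; see the recent accounts in [AL, DK].

Two recent papers supply tools that we use. For the SK model at zero field, Aronow and Lopatto [AL] proved a Parisi formula with error $O(N^{-1/2})$, improved to $O(N^{-2/3})$ at low temperature, together with polynomial variance bounds. Boursier and Mourrat [BM] adapted their method to sets of fixed magnetization, in order to identify limit free energies with a field.

### New results

Let $\beta<\infty$. For a measure $\mu$ of mass $\beta$ on $[0,1]$, put $\gamma(r)=\mu[0,r]$ and let $\Phi_\gamma$ solve
$$\partial_r\Phi_\gamma+\tfrac12\xi''(r)\big(\partial_x^2\Phi_\gamma+\gamma(r)(\partial_x\Phi_\gamma)^2\big)=0,\qquad \Phi_\gamma(1,x)=\beta^{-1}\log(2\cosh\beta x).$$
The Parisi formula [T1, P] states that $\mathbb Ef_{N,\beta}/N$ converges to
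$$P(\beta)=\min_\mu\Big\{\mathbb E\Phi_\gamma(0,h_1)-\frac12\int_0^1r\gamma(r)\xi''(r)\,dr\Big\}.$$
Let $\mu_P$ be the minimizer [AC] and $\gamma_P$ its distribution function. Write $\Phi=\Phi_{\gamma_P}$ and $d=\min\operatorname{supp}\mu_P$. Let $g$ be a standard Gaussian variable, with density $\varphi$. Define
$$\nu(\beta)=\operatorname{Var}\Phi\big(d,\,h+\sqrt{\xi'(d)}\,g\big)-\big(d\xi'(d)-\xi(d)\big),\qquad \delta_N=N^{-1/4}\log N .$$
The positive constants $c,C,N_0$ below depend only on $(\xi,h)$ and may change from line to line. In particular, they do not depend on $\beta$.

**Theorem 1.** *The limit $\nu(\infty)=\lim_{\beta\to\infty}\nu(\beta)$ exists, and $c\le\nu(\beta)\le C$ for $\beta\in[1,\infty]$. Let*
$$W=\frac{f_{N,\beta}-\mathbb Ef_{N,\beta}}{\sqrt{N\nu(\beta)}} .$$
*For all $N\ge N_0$ and $\beta\in[1,\infty]$:*

*(a) $d_{\rm TV}(W,g)\le C\delta_N$.*

*(b) $|N^{-1}\operatorname{Var}f_{N,\beta}-\nu(\beta)|\le C\delta_N$.*

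*(c) On $\{|x|\le c\sqrt N\}$ the law of $W$ has a density $p_N$, and*
$$\Big|\log\frac{p_N(x)}{\varphi(x)}\Big|\le C\Big(\delta_N+\frac{|x|}{\sqrt N}\Big)(1+x^2).$$

With odd interactions, the central limit theorem at all temperatures is itself new. The rate and the local estimate are new even for the SK model at low temperature. For even models, $\nu(1)$ equals the variance $\int_0^1\xi(u_t)\,dt$ of [CDP], by uniqueness of the limit law. I do not claim that the exponent $1/4$ is optimal.

For a random variable $Z$ write $\Lambda_\lambda[Z]=\lambda^{-1}\log\mathbb Ee^{\lambda Z}$ and $\Lambda_0[Z]=\mathbb EZ$. Theorem 1 follows from the next result.

**Theorem 2.** *There is $\lambda_0=\lambda_0(\xi,h)>0$ such that, for $N\ge N_0$, $1\le\beta\le N$ and $|\lambda|\le\lambda_0$,*
$$N^{-1}\Lambda_\lambda[f_{N,\beta}]\le P(\beta)+\tfrac12\lambda\nu(\beta)+C(\lambda^2+\delta_N^2),\tag{1.1}$$
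$$N^{-1}\mathbb Ef_{N,\beta}\ge P(\beta)-CN^{-1/2}\log N.\tag{1.2}$$

In particular, the Parisi formula holds with error $O(N^{-1/2}\log^2N)$ for every mixture with a field.

### Method

We do not use disorder chaos. By Ehrhard's inequality, $W$ has the law of $T(g)$ for a convex function $T$. Comparing $T$ with its tangent lines, Theorem 2 at $\pm\lambda$ forces $T'\approx1$. Gaussian convexity was used earlier for moment and variance bounds in spin glasses in [C, AL].

The bound (1.1) uses Guerra's interpolation [G] for fractional moments [T2]. With odd interactions the remainder has no sign. We control it by a quantitative positivity estimate, based on covariance decay as in Eldan's stochastic localization [El]. This estimate is not available where the order parameter is negative, which happens when $\lambda<0$. We absorb that part of the remainder into the positive contribution of slightly higher levels.

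The proof of (1.2) adapts the finite-$N$ minimizer and the Brascamp–Lieb argument of [AL]. As in [BM], we work at fixed magnetization.

## 2. The interpolating functional

Changing the signs of any set of spins preserves the law of $Y$. We may therefore assume $h\ge0$. If $h=0$, we may also replace each $h_i$ by $|h_i|$. This changes neither the law of $f_{N,\beta}$ nor the Parisi functional, because $\Phi_\gamma(r,\cdot)$ is even.

So in Sections 2–5 we take $h_i=h+b_1z_i$, where the $z_i$ are i.i.d., standard normal if $h>0$ and half-normal if $h=0$. Put $\mathbf h=(h_i)_{i\le N}$. Write $Y(\sigma)=G\cdot y_\sigma$, with $G$ a finite-dimensional standard Gaussian vector.

Fix $\beta\in[1,\infty)$, a set $\Omega\subset\{-1,1\}^N$ with $|\Omega|\ge2$, a time $t\in[0,1]$, and $|\lambda|\le1/2$. For a measure $\mu$ of mass $\beta-\lambda$ on $[0,1]$, put
$$\gamma(r)=\lambda+\mu[0,r],\qquad v(r)=(1-t)\xi_0'(r).$$
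For each $G$, let $U$ solve on $[0,1]\times\mathbb R^N$
$$\partial_rU+\tfrac12v'\big(\operatorname{Tr}\nabla^2U+\gamma|\nabla U|^2\big)=0,\qquad U(1,x)=\frac1\beta\log\sum_{\sigma\in\Omega}e^{\beta(\sqrt tY(\sigma)+x\cdot\sigma)} .\tag{2.1}$$

We use the standard regularity theory of this equation, which is the same as in dimension one [AC, JT]. For step functions $\gamma$, the Cole–Hopf formula gives the solution, and $|\partial_{x_i}U|\le1$. The maximum principle gives
$$|U_\gamma-U_{\hat\gamma}|\le\frac N2\int_0^1|\gamma-\hat\gamma|\,dv,\tag{2.2}$$
which defines $U$ for all $\mu$ by continuity.

For fixed $N$ and $\beta$, the derivatives of $U$ of positive order in $(G,x)$ are bounded uniformly in $\mu$. For orders one and two this follows from (2.4) and (2.5) below, and the higher derivatives solve linear equations with bounded coefficients. These derivatives are continuous in $r$. By (2.2) and interpolation, they converge uniformly when $\gamma$ converges in $L^1$.

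Define
$$\mathcal A(t,\mu)=\frac1N\Lambda_\lambda[U(0,\mathbf h)]-\frac12\int_0^1r\gamma(r)\,dv(r).$$
If $\Omega$ is the whole cube, then $\mathcal A(1,\mu)=N^{-1}\Lambda_\lambda[f_{N,\beta}]$ and
$$\mathcal A(0,\mu)=\mathcal P_\lambda(\gamma):=\Lambda_\lambda[\Phi_\gamma(0,h_1)]-\frac12\int_0^1r\gamma(r)\xi''(r)\,dr .\tag{2.3}$$

We attach to these data a probability measure $\mathbf P$, with expectation $\mathbf E$, in three steps.

1. Sample $(G,\mathbf h)$ from its law tilted by $e^{\lambda U(0,\mathbf h)}$.
2. With an independent Brownian motion $B$, solve $dX_r=\gamma(r)\nabla U(r,X_r)\,dv+dB_{v(r)}$, $X_0=\mathbf h$.
3. Sample $\sigma\in\Omega$ with weights proportional to $e^{\beta(\sqrt tY(\sigma)+X_1\cdot\sigma)}$.

Let $\mathcal F_r$ be generated by $G$, $\mathbf h$ and the path of $B$ up to time $v(r)$. Put
$$m_r=\mathbf E[\sigma|\mathcal F_r],\quad \Sigma_r=\operatorname{Cov}(\sigma|\mathcal F_r),\quad D_r=\nabla^2U(r,X_r),\quad Q_r=\frac{|m_r|^2}N,\quad S(r)=\mathbf EQ_r .$$
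Let $R_r=\sigma\cdot\sigma'/N$, where $\sigma'$ is a conditionally independent copy of $\sigma$ given $\mathcal F_r$. For matrices, $\|\cdot\|$ is the Hilbert–Schmidt norm.

### Identities

Add $\varepsilon F(\sigma)$ to the energy in (2.1), and denote derivatives at $\varepsilon=0$ by dots. With $\mathcal L=\partial_r+v'(\frac12\operatorname{Tr}\nabla^2+\gamma\nabla U\cdot\nabla)$, we have
$$\mathcal L\dot U=0,\qquad \mathcal L\ddot U=-v'\gamma|\nabla\dot U|^2.$$
At $(1,X_1)$, these derivatives equal $\mathbf E[F|\mathcal F_1]$ and $\beta\operatorname{Var}(F|\mathcal F_1)$. Itô's formula gives
$$\dot U(r,X_r)=\mathbf E[F|\mathcal F_r].\tag{2.4}$$
This martingale has quadratic variation $|\nabla\dot U|^2dv$. Itô's formula for $\ddot U$ and Fubini's theorem then give
$$\ddot U(r,X_r)=\gamma(r)\operatorname{Var}(F|\mathcal F_r)+\int_{(r,1]}\mathbf E\big[\operatorname{Var}(F|\mathcal F_{r'})\,\big|\,\mathcal F_r\big]\,\mu(dr').\tag{2.5}$$
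Taking $F$ linear in $\sigma$, we obtain
$$m_r=\nabla U(r,X_r),\quad dm_r=D_r\,dB_{v(r)},\quad S'(r)=\frac{v'(r)}N\mathbf E\|D_r\|^2,\quad D_r\succeq\gamma(r)\Sigma_r .\tag{2.6}$$
If $\gamma\ge0$, then $U(r,\cdot)$ is jointly convex in $(G,x)$, since the Cole–Hopf steps preserve convexity by Hölder's inequality.

Put $\Delta(x,r)=\xi(x)-\xi(r)-\xi'(r)(x-r)$ and $\theta(r)=r\xi'(r)-\xi(r)$. Thus $\Delta(x,r)=\xi_0(x)-x\xi_0'(r)+\theta(r)$.

**Lemma 3 (Guerra's identity).** *The function $\mathcal A(\cdot,\mu)$ is continuous on $[0,1]$, and for $0<t<1$,*
$$\partial_t\mathcal A(t,\mu)=-\frac12\int\mathbf E\Delta(R_r,r)\,\mu(dr).$$

*Proof.* Continuity follows from the maximum principle. Differentiating (2.1) in $t$ and applying Itô's formula gives
$$\partial_t\Lambda_\lambda[U(0,\mathbf h)]=\frac{\mathbf EY(\sigma)}{2\sqrt t}-\frac12\int_0^1\mathbf E\big[\operatorname{Tr}D_r+\gamma(r)|m_r|^2\big]\xi''(r)\,dr .$$
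By (2.5), the expectation in the integral equals $N\big(\beta-\int_{(r,1]}S\,d\mu\big)$. Hence the integral equals $N\big(\beta\xi_0'(1)-\int\xi_0'S\,d\mu\big)$.

Next use Gaussian integration by parts in $G$, and (2.4)–(2.5) for the coordinates of $y_\sigma$. With $U$ evaluated at $(0,\mathbf h)$,
$$\frac{\mathbf EY(\sigma)}{\sqrt t}=\frac1t\mathbf E\big[\operatorname{Tr}\nabla_G^2U+\lambda|\nabla_GU|^2\big]=N\Big(\beta\xi_0(1)-\int\mathbf E\xi_0(R_r)\,\mu(dr)\Big).$$
Finally, $\int_0^1r\gamma\xi''\,dr=\beta\theta(1)-\int\theta\,d\mu$ and $S(r)=\mathbf ER_r$. Adding the three contributions proves the lemma. ∎

### Minimizers

Let $\lambda=0$ and $t<1$. By (2.2) and compactness, $\mathcal A(t,\cdot)$ has a minimizer. Put
$$J(r)=\int_0^r(S(r')-r')\,dv(r').$$

**Lemma 4.** *Let $\mu$ be a minimizer, and suppose that $S(0)\ge q_0>0$. For every other measure $\hat\mu$ of mass $\beta$, with distribution function $\hat\gamma$,*
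$$\int_0^1(\hat\gamma-\gamma)\,dJ\ge0.\tag{2.7}$$
*Every $r\in\operatorname{supp}\mu$ maximizes $J$, lies in $[q_0,1)$, and satisfies*
$$S(r)=r,\qquad \mathbf E\|D_r\|^2\le\frac N{(1-t)\xi''(q_0)}.\tag{2.8}$$
*Moreover, $\int_0^1\gamma(r)\,dr\le((1-t)\xi''(q_0))^{-1/2}$.*

*Proof.* The derivative $\dot U$ of $U$ in the direction $\hat\gamma-\gamma$ vanishes at $r=1$ and solves $\mathcal L\dot U=-\frac12v'(\hat\gamma-\gamma)|\nabla U|^2$. So the derivative of $\mathcal A$ in this direction is half the left side of (2.7). This proves (2.7).

By Fubini's theorem, (2.7) says that $\int J\,d\mu\ge\int J\,d\hat\mu$. Hence $\mu$ is supported on the maximizers of $J$.

Since $S$ is nondecreasing and $v'>0$ on $(0,1]$, the function $J$ strictly increases on $[0,q_0]$. Since $S(1)<1$, it strictly decreases near $1$. Every maximizer is therefore interior, and satisfies $S(r)=r$ and $S'(r)\le1$. Now (2.8) follows from (2.6).

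At $r=\min\operatorname{supp}\mu$, formula (2.5) gives
$$\mathbf E\operatorname{Tr}D_r=N\int(1-r')\,\mu(dr')=N\int_0^1\gamma(r')\,dr' .$$
The last claim follows from $\operatorname{Tr}D_r\le\sqrt N\|D_r\|$ and (2.8). ∎

## 3. The scalar problem

In this section $N=1$, $\Omega=\{-1,1\}$ and $t=0$. We write $\Gamma$ and $J_P$ for the functions $S$ and $J$ associated with $\lambda=0$ and $\mu_P$.

The function $\Phi(r,\cdot)$ is even and convex. Hence $\Phi_x$ vanishes at $x=0$, and for $x\ge0$,
$$(\partial_r+\tfrac12v'\partial_x^2)\Phi_x=-v'\gamma_P\Phi_x\Phi_{xx}\le0,\qquad\Phi_x(1,x)\ge\tanh x .$$
Comparison with the heat equation on the half-line gives $\Phi_x(0,x)\ge\mathbb E\tanh(x+B_{v(1)})$ for $x\ge0$. An odd function that is nonnegative on $[0,\infty)$ has nonnegative mean under the law of $h_1$. Therefore
$$w:=\mathbb E\Phi_x(0,h_1)\ge w_0:=\mathbb E\tanh(h_1+B_{v(1)})>0.\tag{3.1}$$

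**From now on $q_0=w_0^2/4$.** This number does not depend on $\beta$. Since $\Gamma(0)\ge w^2\ge q_0$, Lemma 4 applies to $\mu_P$.

On $[0,d)$ we have $\gamma_P=0$. There $\Phi(r,X_r)$ is a martingale with quadratic variation $\Phi_x^2\,dv$. It follows that
$$\nu(\beta)=\operatorname{Var}\Phi(0,h_1)+J_P(d).\tag{3.2}$$
Since $d$ maximizes $J_P$, we get
$$C\ge\nu(\beta)\ge J_P(q_0)\ge\int_0^{q_0}(q_0-r)\xi''(r)\,dr=\xi_0(q_0)>0.\tag{3.3}$$

For $0<u\le\beta$, let $q_P(u)=\min\{r:\gamma_P(r)\ge u\}$. This point belongs to $\operatorname{supp}\mu_P$.

**Lemma 5.** *Fix $K\ge2$, and let $a>0$ satisfy $|\lambda|\le a\le1/K$. Put $r_*=q_P(Ka)$. Define $\gamma^\circ=\lambda$ on $[0,r_*)$ and $\gamma^\circ=\gamma_P$ on $[r_*,1]$. Then*
$$\mathcal P_\lambda(\gamma^\circ)=P(\beta)+\tfrac12\lambda\nu(\beta)+O(a^2),$$
*with a constant depending only on $\xi,h,K$.*

*Proof.* Put $\Psi=\Phi_{\gamma^\circ}-\Phi$. Then $\Psi(r_*,\cdot)=0$. Since $\gamma_P\le Ka$ on $[0,r_*)$, (2.2) gives $\Psi=O(a)$.

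Let $X$ be the diffusion associated with $\mu_P$. For $r<r_*$, the drift of $\Psi(r,X_r)$ with respect to $dv$ is
$$-\tfrac12\big(\lambda(\Phi_x+\Psi_x)^2-\gamma_P\Phi_x^2\big)+\gamma_P\Phi_x\Psi_x=-\tfrac12(\lambda-\gamma_P)\Phi_x^2+O(a|\Psi_x|).$$
In particular the drift is $O(a)$. So $\int_0^{r_*}\Psi_x\,dB_{v(r)}=O(a)$, and Itô's isometry gives $\mathbb E\int_0^{r_*}\Psi_x^2\,dv=O(a^2)$. Taking expectations in Itô's formula,
$$\mathbb E\Psi(0,h_1)=\frac12\int_0^{r_*}(\lambda-\gamma_P)\Gamma\,dv+O(a^2).$$

For a $1$-Lipschitz function $Z$ of $h_1$, we have $\Lambda_\lambda[Z]=\mathbb EZ+\frac\lambda2\operatorname{Var}Z+O(\lambda^2)$. Also, $\operatorname{Var}\Phi_{\gamma^\circ}(0,h_1)=\operatorname{Var}\Phi(0,h_1)+O(a)$. Thus
$$\mathcal P_\lambda(\gamma^\circ)-P(\beta)=\frac\lambda2\operatorname{Var}\Phi(0,h_1)+\frac12\int_0^{r_*}(\lambda-\gamma_P)\,dJ_P+O(a^2).$$
The function $J_P$ is constant on $\operatorname{supp}\mu_P$. Hence $J_P(r_*)=J_P(d)$, and
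$$\int_0^{r_*}\gamma_P\,dJ_P=\int_{[0,r_*]}\big(J_P(r_*)-J_P\big)\,d\mu_P=0.$$
Now use (3.2). ∎

## 4. Proof of (1.1)

### A quantitative positivity estimate

The next lemma says that the overlap is usually close to the nonnegative quantity $Q_r$.

**Lemma 6.** *In the setting of Section 2, suppose that $\gamma(r_0)\ge0$. For $r\ge r_0$ put $s(r)=N\int_{r_0}^r\gamma^2\,dv$.*

*(i) For each $\rho\in(0,1)$ there is $C_\rho$, depending only on $\rho$, such that*
$$\int_{r_0}^1\mathbf P(|R_r-Q_r|>\rho)\,ds(r)\le C_\rho\log(2+s(1)).$$

*(ii) Let $(m,\sigma)$ and $(m',\sigma')$ be conditionally independent continuations given $\mathcal F_{r_0}$. For $r\ge r_0$,*
$$\mathbf E\Big(\frac{\sigma\cdot\sigma'-m_r\cdot m_r'}N\Big)^2\le\frac4{1+s(r)}.$$

*Proof.* Let $\tau\in[r_0,1]$ be a stopping time, and let $e$ be an $\mathcal F_\tau$-measurable vector with $|e|^2\le N$. For $r\ge\tau$ put $V_r=N^{-2}e\cdot\Sigma_re\in[0,1]$.

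By (2.6), $V$ has drift $-N^{-2}|D_re|^2dv$, and
$$|D_re|^2\ge(e\cdot D_re)^2/N\ge\gamma(r)^2N^3V_r^2.$$
So the drift of $V$ is at most $-V^2ds$.

Put $y=1+s(r)-s(\tau)$. The drift of $yV$ is at most $(V-yV^2)\,ds\le(y^{-1}-V)\,ds$. Therefore
$$\mathbf E\Big[\int_\tau^1V_r\,ds(r)\,\Big|\,\mathcal F_\tau\Big]\le1+\log(1+s(1)).\tag{4.1}$$
The drift of $y^2V$ is at most $(2yV-y^2V^2)\,ds\le ds$. For $\tau=r_0$ this gives
$$\mathbf E[V_r|\mathcal F_{r_0}]\le(1+s(r))^{-1}.\tag{4.2}$$

For (ii), write
$$\sigma\cdot\sigma'-m_r\cdot m_r'=(\sigma-m_r)\cdot\sigma'+m_r\cdot(\sigma'-m_r').$$
Apply (4.2) to each term, conditioning on the other continuation.

For (i), let $\sigma,\sigma'$ be conditionally independent given $\mathcal F_r$. Then
$$N(R_r-Q_r)=(\sigma-m_r)\cdot(\sigma'-m_r)+m_r\cdot(\sigma-m_r)+m_r\cdot(\sigma'-m_r).\tag{4.3}$$
We bound the probability that each term exceeds $\rho N/3$ in absolute value.

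The first term has second moment $\mathbf E\|\Sigma_r\|^2$. By (2.6),
$$\int_{r_0}^1N^{-2}\mathbf E\|\Sigma_r\|^2\,ds\le N^{-1}\int_{r_0}^1\mathbf E\|D_r\|^2\,dv\le1.$$
By Chebyshev's inequality, this term contributes at most $9\rho^{-2}$.

For the other two terms, define $\tau_0=r_0$ and
$$\tau_{j+1}=1\wedge\inf\{r>\tau_j:|m_r-m_{\tau_j}|\ge\rho\sqrt N/12\}.$$
Orthogonality of martingale increments gives $\sum_j\mathbf P(\tau_j<1)\le1+144\rho^{-2}$.

For $\tau_j\le r<\tau_{j+1}$ we have $|(m_r-m_{\tau_j})\cdot(\sigma-m_r)|\le\rho N/6$. Let $V^{(j)}$ be the process $V$ for $e=m_{\tau_j}$. On this interval,
$$\mathbf P\big(|m_r\cdot(\sigma-m_r)|>\rho N/3\,\big|\,\mathcal F_r\big)\le36\rho^{-2}V_r^{(j)}.$$
Integrate with respect to $ds$, apply (4.1) on $\{\tau_j<1\}$, and sum over $j$. ∎

### Choice of constants

There are $\rho\in(0,1)$ and $c_1,C_1>0$, depending only on $(\xi,h)$, such that for $r\in[q_0/2,1]$ and $x\in[-1,1]$,
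$$|\Delta(x,r)|\le C_1,\qquad \Delta(x,r)\ge0\ \text{ if }x\ge-r-4\rho,\qquad\Delta(x,r)\ge c_1\ \text{ if }x\ge r+\rho.\tag{4.4}$$
Indeed, for $x\ge0$ we have $\Delta\ge0$ by convexity. For $-r\le x\le0$ we have $|\xi_0(x)|\le|x|\xi_0'(r)$, so $\Delta(x,r)\ge\theta(q_0/2)>0$. Lipschitz continuity then gives the second assertion for small $\rho$. The third holds with $c_1=\xi''(q_0/2)\rho^2/2$.

Set
$$K=2+4C_1/c_1,\qquad\lambda_0=1/K,\qquad a=\max(|\lambda|,N^{-1/4}).$$
Take $N_0$ so large that $N_0^{-1/4}\le\min(\lambda_0,\rho,q_0/2)$.

### The trial measure

Let $\Omega$ be the whole cube. Let $\mu$ be the image of Lebesgue measure on $(\lambda,\beta]$ under the nondecreasing map
$$q(u)=q_P(u\vee Ka)-\frac{N^{-1/2}}{u\vee a}\ \in[q_0/2,1].$$
Without the second term, this construction gives the function $\gamma^\circ$ of Lemma 5. Since $\beta\le N$,
$$\int_0^1|\gamma-\gamma^\circ|\,dr=\int_\lambda^\beta\frac{N^{-1/2}}{u\vee a}\,du\le CN^{-1/2}\log N .$$
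By (2.2), (2.3) and Lemma 5,
$$\mathcal A(0,\mu)\le P(\beta)+\tfrac12\lambda\nu(\beta)+C(\lambda^2+\delta_N^2).\tag{4.5}$$

Fix $t\in(0,1)$. Put $r_0=q(a)$ and $\varepsilon_t=N^{-1/2}/(1-t)$. Then $\gamma(r_0)\ge a>0$, so Lemma 6 applies, and $s(1)\le CN^3$.

For almost every $u>a$ we have $\gamma(q(u))\ge u$ and $q'(u)\ge N^{-1/2}u^{-2}$. Also $v'\ge c(1-t)$ on $[r_0,1]$. The change of variables inequality for monotone maps gives, for Borel $F\ge0$,
$$\int_a^\beta F(q(u))\,du\le\sqrt N\int_{r_0}^1F\gamma^2\,dr\le C\varepsilon_t\int_{r_0}^1F\,ds.\tag{4.6}$$
Taking $F=\mathbf 1_{[r_0,q(2a)]}$, we get
$$s(q(2a))\ge ca/\varepsilon_t.\tag{4.7}$$

### The levels $u>a$

For $r=q(u)$ put
$$p(u)=\mathbf P(|R_r-Q_r|>\rho),\qquad\pi(u)=\mathbf P(Q_r\ge r+2\rho).$$
Since $Q_r\ge0$, (4.4) gives $\mathbf E\Delta(R_r,r)\ge c_1\pi(u)-(c_1+C_1)p(u)$. By (4.6) and Lemma 6(i),
$$\int_a^\beta\mathbf E\Delta(R_{q(u)},q(u))\,du\ge c_1\int_a^\beta\pi(u)\,du-C\varepsilon_t\log N.\tag{4.8}$$

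### The levels $\lambda<u\le a$

These levels have total mass at most $2a$, and all of them satisfy $q(u)=r_0$.

Take any $u\in[2a,Ka]$ and put $r=q(u)$. Then $r_0\le r\le r_0+\rho$. Consider two conditionally independent continuations given $\mathcal F_{r_0}$. If $Q_r<r+2\rho$ for both, the Cauchy–Schwarz inequality gives $m_r\cdot m_r'/N\ge-r_0-3\rho$. By Lemma 6(ii) and (4.7),
$$\mathbf P(R_{r_0}<-r_0-4\rho)\le2\pi(u)+C\varepsilon_t/a .$$
Average this over $u\in[2a,Ka]$ and use (4.4). We obtain
$$(a-\lambda)\,\mathbf E\Delta(R_{r_0},r_0)\ge-\frac{4C_1}{K-2}\int_{2a}^{Ka}\pi(u)\,du-C\varepsilon_t.\tag{4.9}$$

By our choice of $K$, the coefficient $4C_1/(K-2)$ equals $c_1$. Adding (4.8) and (4.9) therefore gives
$$\int\mathbf E\Delta(R_r,r)\,\mu(dr)\ge-C\varepsilon_t\log N.$$
By Lemma 3, $\partial_t\mathcal A\le C\varepsilon_t\log N$. We use this for $t\le1-N^{-2}$. For larger $t$ we use the trivial bound $\partial_t\mathcal A\le C\beta\le CN$. Integration gives
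$$\mathcal A(1,\mu)-\mathcal A(0,\mu)\le CN^{-1/2}\log^2N=C\delta_N^2.$$
Together with (4.5), this proves (1.1). ∎

## 5. Proof of (1.2)

In this section $\lambda=0$. Recall $w\in[w_0,1)$ from (3.1). Let $\bar w$ be the largest value of $N^{-1}\sum_i\sigma_i$ that does not exceed $w$, and take
$$\Omega=\Big\{\sigma:\sum_i\sigma_i=N\bar w\Big\}.$$
For $N\ge N_0$ we have $w_0/2\le\bar w<1$. Hence $|\Omega|\ge2$. Also $S(0)\ge\bar w^2\ge q_0$ for every $t$ and $\mu$, so Lemma 4 applies to all minimizers.

Put $\mathcal M(t)=\min_\mu\mathcal A(t,\mu)$. Then $\mathcal M(1)\le N^{-1}\mathbb Ef_{N,\beta}$.

### The initial value

**Lemma 7.** $\mathcal M(0)\ge P(\beta)-CN^{-1/2}\log N$.

*Proof.* Let $\gamma$ and $U$ correspond to a minimizer at $t=0$. Take $N$ independent copies $(h_i,B^i,X^i,\sigma_i)$ of the scalar system associated with $\mu_P$. Put $\alpha_r^i=\Phi_x(r,X_r^i)$, a martingale with second moment $\Gamma(r)$. Set
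$$\hat X=\mathbf h+B_{v(1)}+\int_0^1\gamma\alpha\,dv=X_1+\int_0^1(\gamma-\gamma_P)\alpha\,dv .$$
By Lemma 4, the coordinates of the last integral are bounded by $C$, and $\mathbb E\max_i\hat X_i^2\le C\log N$.

Apply Itô's formula to $U$ along the process with drift $\gamma\alpha$. Since $\gamma|\alpha-\nabla U|^2\ge0$,
$$\mathbb EU(0,\mathbf h)\ge\mathbb EU(1,\hat X)-\frac N2\int_0^1\gamma\Gamma\,dv.\tag{5.1}$$

The $\sigma_i$ are i.i.d. with mean $w$. Flip $n=\frac12|\sum_i\sigma_i-N\bar w|$ of them, by a fixed rule, to obtain $\hat\sigma\in\Omega$. Then $\mathbb En^2\le CN$, and $|\hat X\cdot(\sigma-\hat\sigma)|\le2n\max_i|\hat X_i|$.

Let $\operatorname{Ent}$ denote conditional Shannon entropy given $(\mathbf h,B)$, averaged over $(\mathbf h,B)$. We can recover $\sigma$ from $\hat\sigma$, the number $n$, and the list of flipped sites. Hence
$$\operatorname{Ent}(\sigma)\le\operatorname{Ent}(\hat\sigma)+(1+\mathbb En)\log(N+1).$$
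The Gibbs variational principle now gives
$$\begin{aligned}\mathbb EU(1,\hat X)&\ge\mathbb E\,\hat X\cdot\hat\sigma+\beta^{-1}\operatorname{Ent}(\hat\sigma)\\&\ge\mathbb E\,\hat X\cdot\sigma+\beta^{-1}\operatorname{Ent}(\sigma)-C\sqrt N\log N\\&=N\,\mathbb E\Phi(1,X^1_1)+N\int_0^1(\gamma-\gamma_P)\Gamma\,dv-C\sqrt N\log N.\end{aligned}$$
The last line holds because $\sigma$ is a Gibbs sample for the field $X_1$, and $\alpha$ is its martingale of conditional means.

By Itô's formula, $\mathbb E\Phi(1,X_1^1)=\mathbb E\Phi(0,h_1)+\frac12\int_0^1\gamma_P\Gamma\,dv$. Combining this with (5.1),
$$\mathcal M(0)\ge P(\beta)+\frac12\int_0^1(\gamma-\gamma_P)\,dJ_P-CN^{-1/2}\log N.$$
The integral is nonnegative by (2.7). ∎

### Concentration of the overlap

We use the Brascamp–Lieb inequality [BL]. If a probability measure on an open convex set has density $e^{-\mathcal V}$ with $\nabla^2\mathcal V\succ0$, then every bounded $C^1$ function $F$ satisfies
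$$\operatorname{Var}F\le\mathbb E\big[\nabla F\cdot(\nabla^2\mathcal V)^{-1}\nabla F\big].$$

For a measure $\mu$ of mass $\beta$, put $q(u)=\min\{r:\gamma(r)\ge u\}$ and $L_r=|\sigma-m_r|^2/N$. The next lemma is the estimate of [AL] in our setting.

**Lemma 8.** *For every $\mu$ and every interval $I\subset(0,\beta]$,*
$$\operatorname{Var}\int_IL_{q(u)}\,du\le\frac4{N^2}\int_I\mathbf E\operatorname{Tr}(D_{q(u)}\Sigma_{q(u)})\,du .$$

*Proof.* Note that $\mathbf E\operatorname{Tr}(D_r\Sigma_r)=\mathbf E\,(\sigma-m_r)\cdot D_r(\sigma-m_r)$. Replace $q$ by $2^{-n}\lceil2^nq\rceil$ and let $n\to\infty$. Both sides converge, by the regularity stated in Section 2 and the stability of the equation for $X$. So we may assume $\mu=\sum_{j=1}^k\mu_j\delta_{r_j}$ with $r_1<\dots<r_k$.

Put $r_0=0$ and $r_{k+1}=1$. Write
$$X_{r_j}=\mathbf h+\sum_{i=1}^j\sqrt{v(r_i)-v(r_{i-1})}\,Z_i,\qquad\omega=(G,z,Z_1,\dots,Z_{k+1}),\qquad U_j=U(r_j,X_{r_j}).$$
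The vector $Z_1$ is standard Gaussian. By Girsanov's theorem, for $j\ge1$ the conditional law of $Z_{j+1}$ is the standard Gaussian law tilted by $e^{\gamma(r_j)(U_{j+1}-U_j)}$.

Multiply these tilts by the Gibbs weight of $\sigma$. The joint density of $(\omega,\sigma)$ is then proportional to $e^{-\mathcal V}$, where
$$\mathcal V=\tfrac12|\omega|^2+\sum_{j=1}^k\mu_jU_j-\beta\big(\sqrt tY(\sigma)+X_1\cdot\sigma\big).$$
The domain of $\omega$ is convex: it is the whole space, with $z$ restricted to the positive orthant when $h=0$. The last term of $\mathcal V$ is affine in $\omega$. So, for fixed $\sigma$,
$$\nabla_\omega^2\mathcal V=\mathrm{Id}+\sum_j\mu_j\nabla_\omega^2U_j.$$

The Hessian of $U(r_j,\cdot)$ in $(G,x)$ is positive semidefinite. The Cauchy–Schwarz inequality for this Hessian gives, for every direction $\zeta$,
$$|\zeta\cdot\nabla_\omega L_{r_j}|\le\frac2N\big(\zeta\cdot\nabla^2_\omega U_j\,\zeta\big)^{1/2}\big((\sigma-m_{r_j})\cdot D_{r_j}(\sigma-m_{r_j})\big)^{1/2}.$$
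Now $F=\int_IL_{q(u)}du$ has the form $\sum_j\kappa_jL_{r_j}$ with $0\le\kappa_j\le\mu_j$. A second application of Cauchy–Schwarz gives
$$\nabla F\cdot(\nabla^2\mathcal V)^{-1}\nabla F=\sup_{\zeta\ne0}\frac{(\zeta\cdot\nabla F)^2}{\zeta\cdot\nabla^2\mathcal V\,\zeta}\le\frac4{N^2}\sum_j\kappa_j\,(\sigma-m_{r_j})\cdot D_{r_j}(\sigma-m_{r_j}).$$
The Brascamp–Lieb inequality thus bounds $\mathbf E\operatorname{Var}(F|\sigma)$ by the claimed quantity.

Permutations of the sites preserve the joint law of $(\sigma,m)$ and the value of $F$. They act transitively on $\Omega$. Hence $\mathbf E[F|\sigma]$ is constant, and $\operatorname{Var}F=\mathbf E\operatorname{Var}(F|\sigma)$. ∎

**Lemma 9.** *Let $t<1$ and $\eta=(N(1-t))^{-1/2}$. Every minimizer $\mu$ of $\mathcal A(t,\cdot)$ satisfies*
$$\int\mathbf E(R_r-r)^2\,\mu(dr)\le C\eta\log N.$$

*Proof.* The left side is at most $4\beta$, so we may assume $\eta\le\beta$.

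Let $r=q(u)$. Then $r\in\operatorname{supp}\mu$ and $\gamma(r)\ge u$. By (2.6) and (2.8),
$$\mathbf E\|\Sigma_r\|\le CN\eta/u,\qquad\mathbf E\operatorname{Tr}(D_r\Sigma_r)\le CN^2\eta^2/u.\tag{5.2}$$
Both $\|\Sigma_r\|^2$ and $m_r\cdot\Sigma_rm_r$ are at most $N\|\Sigma_r\|$. Use (4.3) and the identity $L_r=1-Q_r-2m_r\cdot(\sigma-m_r)/N$. This gives
$$\mathbf E(R_r-Q_r)^2+\mathbf E(L_r-1+Q_r)^2\le C\eta/u.\tag{5.3}$$

Divide $(0,\beta]$ into consecutive intervals $I_0,I_1,\dots$ of a common length in $[\eta/2,\eta]$. There are at most $2N^{3/2}$ of them. The interval $I_0$ contributes at most $4\eta$ to the integral.

For $j\ge1$, let $\bar Q_j$ be the average of $Q_{q(u)}$ over $u\in I_j$. On this interval $u\ge j\eta/2$. So Lemma 8, (5.2) and (5.3) give $\operatorname{Var}\bar Q_j\le C/j$.

For $r,r'\in\operatorname{supp}\mu$, the martingale property and (2.8) give
$$\mathbf E(Q_r-Q_{r'})^2\le4N^{-1}\mathbf E|m_r-m_{r'}|^2=4|r-r'|.$$
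Also $\mathbf EQ_r=r$. Therefore, for $u\in I_j$ and $r=q(u)$,
$$\mathbf E(R_r-r)^2\le2\mathbf E(R_r-Q_r)^2+2\operatorname{Var}Q_r\le C\big(j^{-1}+\operatorname{osc}_{I_j}q\big).$$
Integrate over $I_j$ and sum over $j$, using $\sum_j\operatorname{osc}_{I_j}q\le1$. ∎

We can now prove (1.2). By Lemma 3, $\mathcal M$ is Lipschitz. Let $t\in(0,1)$ be a point of differentiability, and let $\mu$ be a minimizer at $t$. The function $\mathcal A(\cdot,\mu)-\mathcal M$ has a minimum at $t$, so $\mathcal M'(t)=\partial_t\mathcal A(t,\mu)$.

Since $\Delta(x,r)\le\frac12\xi''(1)(x-r)^2$, Lemmas 3 and 9 give
$$\mathcal M'(t)\ge-C(N(1-t))^{-1/2}\log N.$$
Integrating over $t$ and applying Lemma 7 proves (1.2). This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 1

We use the following consequence of Ehrhard's inequality and Gaussian isoperimetry ([Eh]; see [V, Section 2]). If $F$ is a convex $L$-Lipschitz function of a standard Gaussian vector, then $F$ has the law of $T(g)$, where $T:\mathbb R\to\mathbb R$ is convex, nondecreasing and $L$-Lipschitz. We write $T'$ for the right derivative.

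**Lemma 10.** *Let $T$ be convex, nondecreasing and $L$-Lipschitz, with $\mathbb ET(g)=0$. Suppose that, for some $s>0$ and $A\ge0$,*
$$\Lambda_s[T(g)]\le\frac s2+A,\qquad\Lambda_{-s}[T(g)]\le-\frac s2+A.$$
*Then $|T'(y)-1|\le6(A+L)/s$ for all $|y|\le s/4$.*

*Proof.* Put $\alpha=T'(y)$ and $\ell=T(y)-\alpha y$. By convexity, $T(g)\ge\ell+\alpha g$. Both $\Lambda_s$ and $\Lambda_{-s}$ are monotone, so $\Lambda_{\pm s}[T(g)]\ge\ell\pm s\alpha^2/2$. Since $\alpha\ge0$, the hypotheses give
$$\frac s2|\alpha-1|\le\frac s2|\alpha^2-1|\le A-\ell .$$
We have $|T(0)|\le L$ and $T(y)\ge T(0)+yT'(0)$. Hence $-\ell\le L+|y|\,|\alpha-T'(0)|$.

At $y=0$ we obtain $|T'(0)-1|\le2(A+L)/s$. For $|y|\le s/4$ we then obtain
$$\frac s2|\alpha-1|\le\frac32(A+L)+\frac s4|\alpha-1|,$$
which is the claim. ∎

**The case $\beta\le N$.** Write $f=f_{N,\beta}$ and $\nu=\nu(\beta)$. Theorem 2 gives
$$\Lambda_\lambda[f]-\mathbb Ef\le N\big(\tfrac12\lambda\nu+C\lambda^2\big)\qquad\text{for }\delta_N\le|\lambda|\le\lambda_0.\tag{6.1}$$

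In the original coordinates $(G,g_1,\dots,g_N)$, the function $f$ is convex and $\sqrt{N\xi(1)}$-Lipschitz. So $W$ has the law of $T(g)$ with $T$ as above, and $L\le C$ by (3.3).

For $\lambda\in[\delta_N,\lambda_0]$, use (6.1) at $\pm\lambda$. Lemma 10 applies with $s=\lambda\sqrt{N\nu}$ and $A=C\sqrt N\lambda^2$. Since $\sqrt N\lambda^2\ge1$, it gives $|T'(y)-1|\le C\lambda$ for $|y|\le\lambda\sqrt{N\nu}/4$.

Choose $\lambda=\max(\delta_N,4|y|/\sqrt{N\nu})$ when this is at most $\lambda_0$. Otherwise use $0\le T'\le L$. We get
$$|T'(y)-1|\le C\epsilon(y)\quad\text{for all }y\in\mathbb R,\qquad\epsilon(y):=\delta_N+|y|/\sqrt N.\tag{6.2}$$
Integrating (6.2) and using $\mathbb ET(g)=0$ gives first $|T(0)|\le C\delta_N$, and then
$$|T(y)-y|\le C\epsilon(y)(1+|y|).\tag{6.3}$$
Thus $\|T(g)-g\|_{L^2}\le C\delta_N$, which proves (b).

Take $c$ small and $N_0$ large. Then $T'\in[3/4,5/4]$ on $[-2c\sqrt N,2c\sqrt N]$, and the image of this interval contains $[-c\sqrt N,c\sqrt N]$ in its interior. At a point $x=T(y)$ with $|x|\le c\sqrt N$, the density of $W$ is $\varphi(y)/T'(y)$, and $1+|y|\le C(1+|x|)$. Hence, by (6.2) and (6.3),
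$$\Big|\log\frac{p_N(x)}{\varphi(x)}\Big|\le\frac{|x^2-y^2|}2+|\log T'(y)|\le C\epsilon(x)(1+x^2).$$
This is (c). Since $1-e^{-z}\le z$, it follows that
$$d_{\rm TV}(W,g)\le\mathbb P(|g|>c\sqrt N)+\int_{|x|\le c\sqrt N}(\varphi-p_N)_+\,dx\le C\delta_N,$$
which is (a).

**The case $N<\beta\le\infty$.** For every size $n$ and every $\beta$,
$$0\le f_{n,\beta}-f_{n,\infty}\le n\beta^{-1}\log2.\tag{6.4}$$
Let $M\ge N_0$ be an integer and let $\beta\in[M,2M]$. By (6.4), $|f_{2M,\beta}-f_{2M,M}|\le2\log2$. Part (b) has already been proved for both variables, so $|\nu(\beta)-\nu(M)|\le C\delta_M$.

Sum this estimate over $M=2^jN$, using $\sum_{j\ge0}\delta_{2^jN}\le C\delta_N$. It follows that $\nu(\infty)$ exists and that
$$|\nu(\beta)-\nu(N)|\le C\delta_N\qquad\text{for }\beta\in[N,\infty].$$
The bounds (3.3) pass to the limit.

By (6.4), we also have $|f_{N,\beta}-f_{N,N}|\le\log2$ for these $\beta$. So (6.1) at inverse temperature $N$ implies (6.1) for every $\beta\in[N,\infty]$, with a larger constant. The argument of the first case now applies without change. ∎

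## References

[AC] A. Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, *Comm. Math. Phys.* 335 (2015).

[AL] P. M. Aronow and P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington–Kirkpatrick model, arXiv:2609.09103.

[BL] H. J. Brascamp and E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, *J. Funct. Anal.* 22 (1976).

[BM] J. Boursier and J.-C. Mourrat, Free energy of non-convex multi-species Ising spin glasses with external fields, arXiv:2610.18350.

[C] W.-K. Chen, A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses, arXiv:2311.08351.

[CDP] W.-K. Chen, P. Dey and D. Panchenko, Fluctuations of the free energy in the mixed $p$-spin models with external field, *Probab. Theory Related Fields* 168 (2017); arXiv:1509.07071.

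[CHL] W.-K. Chen, M. Handschy and G. Lerman, On the energy landscape of the mixed even $p$-spin model, *Probab. Theory Related Fields* 171 (2018).

[DK] P. S. Dey and T. Kang, Fluctuations of the free energy of the Sherrington–Kirkpatrick model with ferromagnetic interaction, arXiv:2608.25362.

[Eh] A. Ehrhard, Symétrisation dans l'espace de Gauss, *Math. Scand.* 53 (1983).

[El] R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, *Probab. Theory Related Fields* 176 (2020).

[G] F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, *Comm. Math. Phys.* 233 (2003).

[GT] F. Guerra and F. L. Toninelli, Central limit theorem for fluctuations in the high temperature region of the Sherrington–Kirkpatrick spin glass model, *J. Math. Phys.* 43 (2002).

[JT] A. Jagannath and I. Tobasco, A dynamic programming approach to the Parisi functional, *Proc. Amer. Math. Soc.* 144 (2016).

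[P] D. Panchenko, The Parisi formula for mixed $p$-spin models, *Ann. Probab.* 42 (2014).

[T1] M. Talagrand, The Parisi formula, *Ann. of Math.* 163 (2006).

[T2] M. Talagrand, Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis, *J. Stat. Phys.* 126 (2007).

[V] P. Valettas, On the tightness of Gaussian concentration for convex functions, arXiv:1706.09446.
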